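\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{{\bf R}}\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}\newcommand{\T}{{\bf T}}
\newcommand{\ve}{\varepsilon}\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\cR}{{\cal R}}\newcommand{\cE}{{\cal E}}
\newcommand{\cN}{{\cal N}}\newcommand{\cL}{{\cal L}}
\newcommand{\cC}{{\cal C}}\newcommand{\cK}{{\cal K}}
\newcommand{\hh}{\mathfrak h}\newcommand{\pp}{\mathfrak p}
\newcommand{\br}{|\kern-.15em|\kern-.15em|}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mes}{mes}\DeclareMathOperator{\rank}{rank}
\newcommand{\Proof}{\noindent{\bf Proof}\ }
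\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\Large\bf On the Relaxation Time\bigskip\\ of Weakly Interacting Fermions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider fermions in $d\ge3$ dimensions with a translation-invariant two-body interaction of strength $\lam$, and study the charges $Q=\sum_kq(k)\hat n(k)$ of the free motion. Kinetic theory predicts that they survive until times of order $\lam^{-2}$, whereas the known general bound gives $|\lam|^{-1}$. Our main result is that, in the thermodynamic limit, the operator norm of $Q(t)-Q$ per unit volume is at most $C|\lam||t|^{1/2}\log^C(2+|t|)$. Hence in every initial state $Q$ survives until the golden rule time, up to a logarithmic factor. This holds for all smooth $q$ for the Fermi gas with an ultraviolet cutoff and for generic hopping in $d\ge5$. For the Hubbard model it holds for an infinite family of $q$. The proof combines a Hilbert--Schmidt bound for Grassmann exponentials, a Morawetz estimate for pairs, and a Gaussian transformation of a small set of critical modes.
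\end{abstract}

\section{Introduction}
The time which an isolated many-body system needs to reach equilibrium is seldom under mathematical control. For a weakly interacting Fermi gas the physical answer has been known since the work of Nordheim and van Hove \cite{vH}. Without interaction every occupation number $\hat n(k)$ is conserved. An interaction of strength $\lam$ produces collisions at the golden rule rate $\lam^2$, so the momentum distribution should be frozen for $t\ll\lam^{-2}$. This separation of scales underlies the quantum Boltzmann equation \cite{ESY,LS1} and the theory of prethermalization \cite{MK,MRD}. The problem is to prove it at positive density and uniformly in the volume.

We first recall what is known. Let $H=H_0+\lam V$ act on $N$ sites and let $Q$ be an extensive local charge of $H_0$. Then $\|[V,Q]\|\le CN$, and hence
\begin{equation}\label{triv}
\|Q(t)-Q\|\le C|\lam t|N,\qquad Q(t):=e^{itH}Qe^{-itH}.
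\end{equation}
This gives the lifetime $|\lam|^{-1}$. The gap between such rigorous linear rates and the expected quadratic rates is discussed in \cite{SM}. Much longer lifetimes are proved when the collisions are energetically obstructed, for instance when $H_0$ has integer spectrum \cite{ADHH}. A dispersive band has no such obstruction. For weakly interacting lattice fermions, the local comparison with the free motion in \cite{AHLT} holds for $t\ll|\lam|^{-1/(d+1)}$, and the expansion in \cite{ZMT} converges for $t=O(|\lam|^{-1})$. In \cite{CC} the collision operator is obtained in a fixed box, in a different scaling and for data near the Fermi ball. The time $\lam^{-2}$ was reached recently by Madsen, Nam, Spohn and Tran \cite{MNST}, who follow the method of \cite{LS2}. Their theorem concerns the two-point time correlation in {\it thermal equilibrium}, for $d\ge4$. We know of no improvement of the time scale in (\ref{triv}) for general nonequilibrium states of these models.

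Our result is the bound
\begin{equation}\label{main}
\|Q(t)-Q\|\le C|\lam|\,|t|^{1/2}\log^C(2+|t|)\,N
\end{equation}
in all sufficiently large volumes. It is an operator inequality, so the initial state is arbitrary. It need not be quasifree, clustering or homogeneous, and it may depend on $\lam$ and $t$. Such a bound cannot come from randomness of the data. It comes from dispersion and the exclusion principle.

Put $J=i[V,Q]$. We deduce (\ref{main}) from the estimate
\begin{equation}\label{cplx}
\|e^{-iT(H+\zeta J)}\|\le\exp(N\log^CT)
\end{equation}
for {\it complex} $\zeta$ of size almost $\eta:=T^{-1/2}$. The advantage of (\ref{cplx}) is that it tolerates factors which are exponential in the volume. Its proof has three steps.
\smallskip\\
{\bf I.} The evolution is represented by the exponential of a quartic Grassmann form. Such an exponential is controlled by the Hilbert--Schmidt norm of the form, provided the form is small as an operator on {\it pairs} of particles.
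\smallskip\\
{\bf II.} This smallness follows from the dispersion of pairs, except on a {\it critical set} $\cC$ of total momenta and frequencies. Up to logarithms, $\cC$ contains at most $N$ modes.
\smallskip\\
{\bf III.} The critical modes are replaced by a classical field, which is included in the one-particle motion without any expansion.
\smallskip

Let us explain the role of the critical set. A particle and a hole with small total momentum $p$ separate at a speed of order $|p|$. For $p$ near zero they stay together during the whole time $T$, and their effective coupling is $\lam T\gg1$. This reflects the large phases which the particles acquire in the mean field of long density waves. So the true motion is far from the free one, and step II has to be carried out in an arbitrary external field. A field can bring a pair together again only by changing velocities. We measure its ability to do so by a quadratic form $\cK$, and prove the dispersive estimates after the removal of about $\cK$ one-particle modes. By the exclusion principle each removed mode costs only a power of $T$. Finally, we give the Gaussian weight in step III a real part which pays for these factors. The error made by this real part is small when $\lam^2T$ is logarithmically small.

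Several ingredients are borrowed. The anticommutator bound for cubic operators goes back to Bell \cite{Be}, and we use it as Christiansen does in \cite{Ch}. The Fock representation of Grassmann integrals is the one behind the usual Gram bounds \cite{FKT,PS}, and time ordering is treated by the classical dyadic decomposition of a triangle. Step III is a Hubbard--Stratonovich transformation \cite{Hu}. A cutoff near a critical set of small measure, with dispersion on the complement, is used for the harmonic crystal in \cite{DKS} and in kinetic theory in \cite{LS2}. Section 5 uses Fourier restriction norms \cite{Bo} and a variant of the interaction Morawetz estimates \cite{CKSTT,PV}.

\begin{remarks}
i) {\rm The exponent $2$ of the resulting lifetime is the one predicted by kinetic theory. We do not prove that relaxation takes place at that time, and we have not tried to optimize the logarithm.}

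ii) {\rm For one particle in a random potential, a gain of the same square root type is proved in \cite{BDH}. There it comes from the randomness.}
\end{remarks}

Our conditions {\bf E1}--{\bf E3} below involve only the motion of two free particles. {\bf E1} and {\bf E2} say that slow pairs are rare. {\bf E3} says that the density of states of a pair can be large only where the pair is slow. The condition {\bf EQ} on the charge is automatic in two of our three examples. For nearest neighbor hopping it is a real restriction, because the band is nested and separable.

Section 2 contains Theorem A and the examples. Step I is carried out in Sections 3 and 4, step II in Sections 5 and 6, and step III in Section 7. The conditions are verified for the examples in the Appendix.

\section{Main results}
\subsection{Dynamics}
Let $d\ge3$, $\Lambda=\Z^d/L\Z^d$ and $N=L^d$. Let $\Lambda^*\subset\T^d=\R^d/2\pi\Z^d$ be the dual lattice. We work in the fermionic Fock space over $\ell^2(\Lambda;\C^n)$. By $\hat n(k)$ we denote the number of particles of momentum $k$, summed over the $n$ spin components. For real $\ve,q\in C^\infty(\T^d)$ and $\lam\in\R$ set
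$$
H=H_0+\lam V,\qquad H_0=\sum_{k\in\Lambda^*}\ve(k)\hat n(k),\qquad Q=\sum_{k\in\Lambda^*}q(k)\hat n(k).
$$
The interaction $V$ is the sum of all lattice translates of $V_0$, a fixed self-adjoint finite linear combination of monomials $a^*(g_1)a^*(g_2)a(g_3)a(g_4)$. The form factors $g$ have Fourier transforms $\hat g\in C^\infty(\T^d;\C^n)$ which do not depend on $L$. This includes every translation-invariant two-body interaction of finite range.

We fix a set ${\cal O}$, which is either $\T^d$ or a closed ball in $\T^d$ containing the supports of all $\hat g$ in its interior. For interactions of finite range ${\cal O}=\T^d$.

\subsection{Conditions on the motion of pairs}
For a function $f$ on $\T^d$ write
$$
f^+(p,k)=f(k)+f(p-k),\qquad f^-(p,k)=f(k)-f(k-p).
$$
Then $\Om:=\ve^\pm$ is the energy of two particles, resp. of a particle and a hole, with total momentum $p$. Their relative velocity is $u:=\nabla_k\Om$. We call $k$ {\it admissible} if both arguments of $f$ lie in ${\cal O}$. All integrals and measures in $k$ are normalized and are restricted to admissible $k$. For $0<\eta\le1/4$ put
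$$
m(y)=\min(|y|+\eta,1),\qquad D[f](p,\om)=\int\frac{|f(p,k)|^2}{m(\om-\Om(p,k))^2}\,dk .
$$
{\it Throughout, $a\lesssim b$ means $a\le C|\log\eta|^Cb$.} The constants $C,c>0$ depend only on $d,n,\ve,q,V_0,{\cal O}$. We assume the following for both signs, for all $\eta$, all $s,y\ge\eta$, and uniformly in $(p,\om)\in\T^d\times\R$.
\medskip\\
{\bf E1} $\ \mes\{(p,k):|u(p,k)|\le s\}\lesssim s^3$.
\medskip\\
{\bf E2} $\ \mes\{(p,k,k'):|u(p,k)|,|u(p,k')|\le s,\ |\Om(p,k)-\Om(p,k')|\le y\}\lesssim ys^2$.
\medskip\\
{\bf E3} $\ D[1]\,D[u]\lesssim\eta^{-2}$.
\medskip\\
The last condition concerns the charge.
\medskip\\
{\bf EQ} $\ D[1]\,\min_{z\in\R}D[q^\pm-z]\lesssim\eta^{-2}$.

\subsection{The lifetime of the charges}
{\bf Theorem A} {\it Let $d\ge3$ and let {\bf E1}--{\bf E3} and {\bf EQ} hold. Then there is a constant $C$ such that (\ref{main}) holds for all $\lam,t\in\R$ and all $L\ge L_0(t)$. In particular, there is $C'$ such that for every $\delta>0$ and all sufficiently small $\lam\ne0$,}
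$$
\limsup_{L\to\infty}N^{-1}\|Q(t)-Q\|\le\delta\qquad\mbox{for}\quad|t|\le\lam^{-2}\big|\log|\lam|\big|^{-C'} .
$$

The theorem follows from the next proposition, which is proved in Sections 3--7.
\begin{pro}\label{pc}
Under the assumptions of Theorem A there are $C,T_0$ such that (\ref{cplx}) holds for $T\ge T_0$, $L\ge L_0(T)$, and all $\lam\in\R$, $\zeta\in\C$ with $|\lam|,|\zeta|\le r_T:=T^{-1/2}\log^{-C}T$.
\end{pro}
{\bf Proof of Theorem A}\ The norm in (\ref{main}) is even in $t$. For $|t|\le T_0$ use (\ref{triv}), and for $|\lam|>r_{|t|}$ use $\|Q\|\le CN$. There remains $t=T\ge T_0$, $|\lam|\le r_T$. The function $\log\|e^{-iT(H+\zeta J)}\|$ is subharmonic and vanishes for real $\zeta$. Comparing it with harmonic measure in the two half-disks of radius $r_T$, we bound its values at $\zeta=\pm iy$ by $C(y/r_T)N\log^CT$. On the other hand,
$$
e^{-iT(H\pm iyJ)}=e^{-iTH}\Big(1\pm y\int_0^TJ(t)\,dt+O(y^2)\Big).
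$$
The integral is self-adjoint, so letting $y\downarrow0$ shows that its norm is at most $Cr_T^{-1}N\log^CT$. Finally, $Q(T)-Q=\lam\int_0^TJ(t)\,dt$. \eop

\subsection{Examples and applications}
The three lemmas of this subsection are proved in the Appendix.

\subsubsection{The Fermi gas with an ultraviolet cutoff}
Consider spin $1/2$ fermions on the continuous torus of side $L$, with kinetic energy $|k|^2$ and interaction $\int\psi_\uparrow^*\psi_\downarrow^*\psi_\downarrow\psi_\uparrow\,dx$. The fields $\psi$ carry a smooth momentum cutoff supported in $|k|\le1$. The integral then equals the sum over the integer points, and the modes with $|k|>1$ decouple. So this is a model of Section 2.1 with ${\cal O}=\{|k|\le3/2\}$.
\begin{lemma}\label{ex1}
Let $d\ge3$ and $\ve(k)=|k|^2$ on ${\cal O}=\{|k|\le3/2\}$. Then {\bf E1}--{\bf E3} hold, and {\bf EQ} holds for every smooth $q$.
\end{lemma}
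Thus the whole momentum distribution is frozen, in the weak sense, on the time interval of Theorem A.

\subsubsection{Generic hopping}
The same is true for most lattice models of finite range in $d\ge5$.
\begin{lemma}\label{ex2}
Let $d\ge5$, ${\cal O}=\T^d$ and $r\ge4$. For an open dense set of real trigonometric polynomials $\ve$ of degree at most $r$ in each variable, {\bf E1}--{\bf E3} hold, and {\bf EQ} holds for every smooth $q$.
\end{lemma}

\subsubsection{The Hubbard model}
\begin{lemma}\label{ex3}
Let $d\ge3$, ${\cal O}=\T^d$ and $\ve(k)=-2\sum_j\cos k_j$. Then {\bf E1}--{\bf E3} hold. Moreover, {\bf EQ} holds for $q(k)=\sum_jf_j(k_j)$, where the $f_j$ are real trigonometric polynomials with $f_j(\pi-k)=-f_j(k)$.
\end{lemma}
Take, for instance, $V=\sum_xn_{x\uparrow}n_{x\downarrow}$ and $q=\cos k_1-\cos k_2$. By symmetry $\langle Q\rangle=0$ in every Gibbs state of $H$. If initially $|\langle Q\rangle|\ge2\delta N$, then $\liminf_{L\to\infty}|\langle Q(t)\rangle|/N\ge\delta$ on the time interval of Theorem A. Hence the weakly coupled Hubbard model in $d\ge3$ cannot thermalize from any such state before the time $\lam^{-2}|\log|\lam||^{-C'}$. We make no claim about the charges which Lemma \ref{ex3} does not cover.

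\section{Bounds for Grassmann exponentials}
In this section all constants are absolute. The norms $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ of a matrix are the operator, Hilbert--Schmidt and trace norms. A 4-tensor is regarded as a matrix indexed by pairs.

Let $\cE$ be a finite-dimensional Hilbert space with orthonormal basis $\theta_i$. We identify an antisymmetric tensor $F$ with the form $\sum F_{i_1\dots i_r}\theta_{i_1}\wedge\dots\wedge\theta_{i_r}$. On the Fock space $\bigwedge\cE$ we have the operators $c_i^*,c_i$, the number operator $\cN$ and the vacuum $1$. Let $\beta$ be an antisymmetric matrix with $\|\beta\|\le1$. The operators
$$
\psi_i=c_i^*+{\sum}_j\beta_{ij}c_j
$$
anticommute with each other, so $\theta_i\mapsto\psi_i$ extends to a representation $\pi$ of the algebra $\bigwedge\cE$. We set $|F|_\beta=\|\pi(F)1\|$. Contraction with $\beta$ in two indices is written $F\beta$ or $\beta F$. A linear map $Z$ of $\cE$ induces a homomorphism $Z_*$ of $\bigwedge\cE$.

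The first lemma allows us to suppress a few modes.
\begin{lemma}\label{cut}
Let $f_1,\dots,f_b\in\cE$ be orthonormal and $0<r_i\le1$. For every form $F$ there are $z_i$ with $|z_i|=r_i$ such that
$$
|e^F|_\beta\le|e^{Z_*F}|_\beta\,{\prod}_ir_i^{-1},
$$
where $Zf_i=z_if_i$, and $Z=1$ on the orthogonal complement of the $f_i$.
\end{lemma}
\Proof Since $f_i\wedge f_i=0$, the form $e^{Z_*F}=Z_*e^F$ is affine in each $z_i$. For an affine vector function $g$, the maximum principle for $g(z)/z$ in $|z|\ge r$ gives $\|g(1)\|\le r^{-1}\max_{|z|=r}\|g(z)\|$. \eop

Let $\gamma_\mu$ denote the Majorana operators $c_j+c_j^*$ and $i(c_j-c_j^*)$.
\begin{lemma}\label{quad}
Let $X_a=\sum x^a_{\mu\mu'}\gamma_\mu\gamma_{\mu'}$ with antisymmetric matrices $x^a$. Suppose that $\sum_a|\tr x^a\Gamma|^2\le\kappa^2\|\Gamma\|_2^2$ for all matrices $\Gamma$. Then
$$
{\sum}_a\{X_a^*,X_a\}\le C\Big({\sum}_a\|x^a\|_2^2+{\sum}_a|\langle1,X_a1\rangle|^2+\kappa^2\cN\Big).
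$$
\end{lemma}
\Proof Passing to real and imaginary parts, we may assume $X_a=X_a^*$. Let $\Phi$ be an eigenvector of $\sum X_a^2-16\kappa^2\cN$ for its largest eigenvalue $E$. The quasifree unit vectors of both parities form a compact spanning set. Choose such a vector $G$ with maximal overlap $|\langle\Phi,G\rangle|>0$, as in the construction of Brueckner orbitals.

Let $X$ be self-adjoint and quadratic, and $X'=X-\langle X\rangle_G$. For complex $z$ the vector $e^{zX'}G$ is a multiple of a quasifree vector. Hence
$$
\Big|\frac{\langle\Phi,e^{zX'}G\rangle}{\langle\Phi,G\rangle}\Big|\le\|e^{zX'}G\|=1+({\rm Re}\,z)^2\langle X'^2\rangle_G+O(|z|^3).
$$
The first order gives $\langle\Phi,X'G\rangle=0$. The second order gives ${\rm Re}\,[\langle\Phi,X'^2G\rangle/\langle\Phi,G\rangle]\le2\langle X'^2\rangle_G$. We apply this to $X_a$ and to $\cN$, and pair the eigenvalue equation with $G$:
$$
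E\le{\sum}_a\big(\langle X_a\rangle_G^2+2\langle X_a'^2\rangle_G\big)-16\kappa^2\langle\cN\rangle_G .
$$
By Wick's theorem $\langle X_a'^2\rangle_G\le C\|x^a\|_2^2$. The covariance $\Gamma_G=\frac i2\langle[\gamma_\mu,\gamma_{\mu'}]\rangle_G$ is an orthogonal matrix, and so is the vacuum covariance $\Gamma_0$. Expanding the square gives $\|\Gamma_G-\Gamma_0\|_2^2=8\langle\cN\rangle_G$. Therefore $\sum\langle X_a\rangle_G^2\le2\sum\langle1,X_a1\rangle^2+16\kappa^2\langle\cN\rangle_G$, and the lemma follows. \eop

\begin{lemma}\label{quart}
Let $F_2,F_4$ be forms of degrees two and four. Let $\Psi$ be a unit vector with at most $M$ particles, $M\ge1$. Then $\|\pi(F_2)\|\le C\|F_2\|_1$, and
\begin{align*}
\|\pi(F_2)\Psi\|&\le C\big(\sqrt M\|F_2\|_2+|\beta F_2|\big),\\
\|\pi(F_4)\Psi\|&\le C\big(\sqrt M(\|F_4\|_2+\|F_4\beta\|_2)+M\|F_4\|+|\beta F_4\beta|\big).
\end{align*}
\end{lemma}
\Proof The first bound follows from the singular value decomposition of $F_2$. For $F$ of degree $r=2$ or $4$ write $\pi(F)=\sum\psi_iB_i$, where $B_i=\sum F_{ij\dots}\psi_j\cdots$. Since $\{c_j,\psi_l\}=\delta_{jl}$,
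$$
\pi(F)={\sum}_ic_i^*B_i-{\sum}_{i,j}B_i\beta_{ij}c_j+(r-1)\pi(\beta F).
$$
By the Cauchy--Schwarz inequality, the matrix element of the first two sums between $\Phi$ and $\Psi$ is at most
\begin{equation}\label{cs}
\|\cN^{1/2}\Phi\|\Big(\sum\|B_i\Psi\|^2\Big)^{1/2}+\Big(\sum\|B_i^*\Phi\|^2\Big)^{1/2}\|\cN^{1/2}\Psi\| .
\end{equation}
We may take $\Phi$ with at most $M+4$ particles. For $r=2$ we have $\sum\|B_i\|^2\le C\|F\|_2^2$, which gives the second bound.

For $r=4$ each $B_i$ is a combination of products of three distinct $\gamma_\mu$, because the $\psi_j$ anticommute. Put $X_{i\mu}=\frac12\{\gamma_\mu,B_i\}$. Then
$$
\{B_i^*,B_i\}\le{\sum}_\mu\{X_{i\mu}^*,X_{i\mu}\}.
$$
Indeed, two monomials with zero or two common factors contribute nothing to either side. Two monomials with one common factor contribute equally to both sides. The diagonal terms are nonnegative and appear three times on the right. The coefficients of the family $X_{i\mu}$ arise from $F_4$ by bounded maps in the single indices, and $\langle1,\psi_k\psi_l1\rangle=\beta_{kl}$. So Lemma \ref{quad} gives
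$$
{\sum}_i\{B_i^*,B_i\}\le C\big(\|F_4\|_2^2+\|F_4\beta\|_2^2+\|F_4\|^2\cN\big).
$$
Insert this in (\ref{cs}), and estimate $\pi(\beta F_4)$ by the second bound. \eop

\begin{pro}\label{exp}
There is $\kappa>0$ with the following property. Let $F=F_2+F_2'+F_4$, where $F_2,F_2'$ have degree two, $\beta F_2=0$, and the 4-form $F_4$ has the tensor
\begin{equation}\label{F4}
R_{ij,kl}+{\sum}_a\big(b^a_{ik}b^a_{jl}-b^a_{il}b^a_{jk}\big).
\end{equation}
Suppose that the $b^a$ are antisymmetric, $R=R^t$, $R\beta=0$ and $\|R\|\le\kappa$. Then
$$
\log|e^F|_\beta\le CA,\qquad A:=1+\|F_4\|_2^2+{\sum}_a\|b^a\|_2^2+\|F_2\|_2^2+\|F_2'\|_1 .
$$
\end{pro}
\Proof Let $\Sigma=\sum b^a(b^a)^*$, so that $\tr\Sigma\le A$. Apply Lemma \ref{cut} to the eigenvectors of $\Sigma$ with eigenvalues $\mu_i>\kappa$, with $r_i=(\kappa/\mu_i)^{1/2}$. There are at most $A/\kappa$ of them, and $\prod r_i^{-1}\le e^{A/\kappa}$. Mark the transformed tensors by a tilde. None of the norms in $A$ increases, and $\sum\tilde b^a(\tilde b^a)^*\le Z\Sigma Z^*\le\kappa$.

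By the Cauchy--Schwarz inequality and antisymmetry, the map $\Gamma\mapsto\sum\tilde b^a\Gamma(\tilde b^a)^t$ has norm at most $\kappa$, both for $\|\cdot\|_2$ and for $\|\cdot\|$. Hence $\|\tilde F_4\|\le3\kappa$. The sum in (\ref{F4}) contributes $2\sum\tilde b^a\beta(\tilde b^a)^t$ to $\tilde F_4\beta$. This matrix has operator norm at most $2\kappa$ and trace norm at most $2A$. The tensors $R$ and $F_2$ are contracted with $Z^t\beta Z$, which may be replaced by $Z^t\beta Z-\beta$. The latter has norm at most 2 and rank at most $2A/\kappa$. Altogether,
$$
\|\tilde F_4\beta\|_2^2+|\beta\tilde F_4\beta|+|\beta\tilde F_2|\le C_\kappa A .
$$
Now Lemma \ref{quart} gives $\|\pi(\tilde F)\Psi\|\le C_\kappa A+C\kappa M$. Fix $\kappa$ so that $C\kappa\le1/8$. Each factor $\pi(\tilde F)$ creates at most four particles, whence
$$
|e^{\tilde F}|_\beta\le\sum_{l\ge0}\frac1{l!}\prod_{j=1}^l\Big(C_\kappa A+\frac j2\Big)=2^{2C_\kappa A+1}.\eqno\Box
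$$

\section{Dyadic representation of the evolution}
From now on $T$ is large and $\eta=T^{-1/2}$.

\subsection{Pair fields}
Let $\hh=\ell^2(\Lambda;\C^n)\oplus\ell^2(\Lambda;\C^n)$ and $\gamma(f)=\sqrt2\,(a^*(f_+)+a(\bar f_-))$. The adjoint of $\gamma(f)$ corresponds to the conjugation $(f_+,f_-)\mapsto(\bar f_-,\bar f_+)$. The word `real' refers to this conjugation, and we use real orthonormal bases. We have $\{\gamma(f),\gamma(f')\}=2(f,f')$, with the associated bilinear form. For a form $F$ over $\hh$, let $\Op F$ be the corresponding antisymmetrized polynomial in the $\gamma(f)$.

The commutator with $Q$ acts on $\hh$ as the operator $q=q(k)\oplus(-q(-k))$, and likewise $H_0$ acts as $\ve$. The velocity is $v=\nabla\ve(k)\oplus\nabla\ve(-k)$. On $\hh\otimes\hh$ we put
$$
\Om=\ve_1+\ve_2,\qquad u=v_1-v_2,
$$
where the subscripts indicate the tensor factor. This space splits into the charges $0,\pm2$. At total momentum $p$, the operators $\Om$, $u$, $q_1+q_2$ are the functions $\ve^+,\nabla_k\ve^+,q^+$ on the component $(+,+)$, and $\ve^-,\nabla_k\ve^-,q^-$ on the component $(+,-)$. The other two components follow by exchange and conjugation.

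Take a finite-dimensional Hilbert space with an orthonormal basis labelled by the vectors $(g,0)$, $(0,\bar g)$, where $g$ runs over the form factors. Let $\pp$ be the Euclidean space of its real antisymmetric 2-tensors. For $\phi:\Lambda\to\pp\otimes\C$, let $w\phi\in\hh\otimes\hh$ be the sum over $x$ of the tensors $\phi(x)$, translated to $x$. The operator $X(\phi)=i\Op(w\phi)$ is self-adjoint for real $\phi$.

The part of degree four of $V_0$ is a real, totally antisymmetric, gauge invariant tensor. We regard it as a symmetric operator $\nu/6$ in $\pp$. Then
\begin{equation}\label{V}
V=\tfrac16\Op(w\nu w^t)+X(\phi^0)+{\rm const},
\end{equation}
where $\phi^0$ is bounded, real, independent of $x$ and of charge zero. Since $X(\phi^0)$ commutes with $Q$,
\begin{equation}\label{J}
J=-\tfrac i6\Op\big(w_q\nu w^t+w\nu w_q^t\big),\qquad w_q:=(q_1+q_2)w .
\end{equation}

A {\it field} is an element of $L^2(\Lambda\times[0,T];\pp\otimes\C)$. We identify $[0,T]$ with a circle and expand in $e^{ipx-i\om t}$, $p\in\Lambda^*$, $\om\in2\pi\Z/T$. A {\it mode} is a triple $(p,\om,\alpha)$. Here $\alpha$ runs over an orthonormal basis of $\pp\otimes\C$ which diagonalizes $\nu$ and the charge, and which is closed under conjugation. A {\it multiplier} is a function of the mode. Its transpose is obtained by the reflection $(p,\om,\alpha)\mapsto(-p,-\om,\bar\alpha)$. Thus real even multipliers preserve real fields.

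Henceforth $\int dk$ means $N^{-1}\sum_k$, and $D[f]$ is the multiplier computed in the charge sector of $\alpha$. Let $\bar q$ be the minimizing constant in {\bf EQ}, that is, the mean of $q_1+q_2$ with the weight $m^{-2}$ (zero if no $k$ is admissible). It is a bounded odd multiplier. The multipliers
$$
D_0=1+D[1],\qquad D_q=1+D[q_1+q_2-\bar q],\qquad D[u]
$$
are even. At fixed $T$ they converge uniformly to their integral versions as $L\to\infty$. So for $L\ge L_0(T)$,
\begin{equation}\label{DD}
D_0\le CT,\qquad D_0D[u]\lesssim T,\qquad D_0D_q\lesssim T,\qquad D[u]\le C/\eta .
\end{equation}
For the last bound, extend the integral to $\T^d$ and integrate by parts: $\int|\nabla\Om|^2F'(\Om)=-\int F(\Om)\Delta_k\Om$, where $F'(y)=m(\om-y)^{-2}$ and $|F(\Om)|\le C/\eta$. The conditions {\bf E1} and {\bf E2} will be used for finitely many dyadic $s,y$. They concern closed sets, so they also pass to the normalized counting measures for $L\ge L_0(T)$. We take $L_0(T)\ge T$.

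\subsection{Time ordering}
Let ${\cal D}$ be the set of dyadic subintervals of $[0,T]$ with lengths $\delta_j=2^{-j}T$, $0\le j\le\ell$, where $\delta_\ell<1$. All estimates will be uniform in $\ell$. Put
$$
\cE=\bigoplus_{I\in{\cal D}}\hh,\qquad\iota_tf=\bigoplus_{I\ni t}f .
$$
Let $\beta$ pair the summands $I$ and $I'$ only if they are the two halves of one dyadic interval. In that case it equals $(\cdot,\cdot)$ if $I$ is the later half, and $-(\cdot,\cdot)$ otherwise. Then $\|\beta\|=1$. Moreover, $\beta(\iota_tf,\iota_{t'}f')$ equals ${\rm sgn}(t-t')(f,f')$ if $t,t'$ lie in different intervals of length $\delta_\ell$, and zero if they lie in the same one. Let ${\rm Pr}:\bigwedge\cE\to\bigwedge\hh$ be induced by the projection onto the summand $I=[0,T]$, and put ${\cal T}(G)=\Op({\rm Pr}\,\pi(G)1)$. Expansion in the $4^{nN}$ monomials gives
\begin{equation}\label{TG}
\|{\cal T}(G)\|\le2^{nN}|G|_\beta .
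\end{equation}
\begin{lemma}\label{time}
Let $F(t)$ be a bounded measurable family of even forms over $\hh$, and ${\bf F}=\int_0^T(\iota_t)_*F(t)\,dt$. Then ${\cal T}(e^{\bf F})$ converges, as $\ell\to\infty$, to the time-ordered exponential of $\int_0^T\Op F(t)\,dt$. Its norm is at most $\exp(C_N\int\|F(t)\|dt)$.
\end{lemma}
\Proof By Wick's theorem and the formula for $\beta(\iota_tf,\iota_{t'}f')$, the operator ${\cal T}(e^{\bf F})$ is the ordered product of $\Op(\exp\int_IF)$ over the intervals of length $\delta_\ell$. Each factor equals $1+\int_I\Op F+O(\delta_\ell^2)$ and has norm at most $\exp(C_N\int_I\|F\|)$. \eop

\section{Dispersion of pairs in an external field}
Let $W$ be a real field, smooth in $t$, with $|W(x,t)|\le C\eta$. The commutator with $X(W(t))$ acts on $\hh$ as a self-adjoint operator $A(t)$. In a real basis its matrix is $4i\,wW(t)$. So its kernel is $O(\eta)$ and decays rapidly off the diagonal. Let $i\dot U=(\ve+A)U$, $U(0)=1$, and define
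$$
\cK(W)=\sum_{\rm modes}D[u]\,|\hat W|^2,\qquad
\cR\phi=\int_0^T\big(\iota_tU(t)^*\big)^{\otimes2}w\phi(t)\,dt\in\cE\otimes\cE .
$$
Define $\cR^q$ in the same way with $w_q$ in place of $w$. These tensors have components only on nested pairs of intervals. Let $\cR_j$ and $\cR_j^q$ be the parts in which the shorter interval has length $\delta_j$.

For a unit vector of $\cE\otimes\cE$, its image under $\cR_j^*$ is $w^*\Psi(t)$, where
\begin{equation}\label{Psi}
\Psi(t)=U(t)^{\otimes2}\Psi_I\quad\mbox{for }t\in I,\ |I|=\delta_j,\qquad{\sum}_I\|\Psi_I\|^2\le2j+1 .
\end{equation}
Here $\Psi_I$ is the sum of the components $(I,I')$ and $(I',I)$ with $I'\supseteq I$. Inside each interval,
$$
\cL\Psi={\bf A}\Psi,\qquad\cL:=i\partial_t-\Om,\quad{\bf A}:=A_1+A_2 .
$$
Put $\varpi_j=\min(1,\delta_j)^{1/4}$, so that $\sum(j+1)^2\varpi_j\lesssim1$. By (\ref{Psi}),
\begin{equation}\label{fine}
\|\cR_j\|+\|\cR_j^q\|\le C\sqrt{(j+1)\delta_j}\lesssim\varpi_j\qquad\mbox{if }\delta_j<1 .
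\end{equation}
For functions of time, $\|\cdot\|$ denotes the $L^2$ norm. The form factors are bounded in momentum space, so for every mode
\begin{equation}\label{dens}
|\widehat{w^*\Phi}(p,\om,\alpha)|\le CN^{-1/2}{\sum}_k|\hat\Phi(k,p-k,\om)| .
\end{equation}
The sum runs over the admissible $k$ in the charge sector of $\alpha$.

\subsection{Estimates for all pairs}
We write $m=m(\om-\Om)$ and $\br\Phi\br=\|m^{1/2}\hat\Phi\|$.
\begin{lemma}\label{mod}
Let $\Phi$ be smooth on each interval of a partition of $[0,T]$ into intervals of length $\delta\ge1$, and let $\cL\Phi$ be computed inside the intervals. Then
\begin{equation}\label{X}
\br\Phi\br^2\lesssim E:=(\eta+\delta^{-1})\|\Phi\|^2+\|\Phi\|\,\|\cL\Phi\| .
\end{equation}
For the function (\ref{Psi}) with $\delta_j\ge1$ we have $\br\Psi\br^2\lesssim1+\eta\delta_j$ and $\|m\hat\Psi\|\lesssim1$.
\end{lemma}
\Proof Let $0<\tau\le\delta$. We use Duhamel's formula when $t$ and $t+\tau$ lie in the same interval, and the supremum otherwise. This gives
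\begin{align}
\|(e^{-i\tau(\om-\Om)}-1)\hat\Phi\|^2&=\int\|\Phi(t+\tau)-e^{-i\tau\Om}\Phi(t)\|^2dt\nonumber\\
&\le\min\big(\tau^2\|\cL\Phi\|^2,4\|\Phi\|^2\big)+4\tau{\sum}_I\sup_{t\in I}\|\Phi(t)\|^2.\label{diff}
\end{align}
Furthermore,
\begin{equation}\label{sob}
\sup_{t\in I}\|\Phi(t)\|^2\le\delta^{-1}\|\Phi\|_{L^2(I)}^2+2\|\Phi\|_{L^2(I)}\|\cL\Phi\|_{L^2(I)} .
\end{equation}
Hence the left side of (\ref{diff}) is at most $C\tau E$. This is trivially true for $\tau>\delta$ as well. Averaging over $0<\tau<2/y$, we get $\|1_{|\om-\Om|\ge y}\hat\Phi\|^2\le CE/y$. Summation over dyadic $y\in[\eta,1]$ gives (\ref{X}).

For (\ref{Psi}) we have $\|\Psi\|^2\lesssim\delta_j$, $\|\cL\Psi\|^2\lesssim\eta^2\delta_j\le1$ and $\sum_I\sup_I\|\Psi(t)\|^2\lesssim1$. So the first bound for $\Psi$ follows from (\ref{X}). The second follows by averaging (\ref{diff}) over $0<\tau<1$. \eop

\begin{lemma}\label{crude}
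The operators $\cR_jD_0^{-1/2}$, $\cR_j^qD_0^{-1/2}$ and $(\cR^q_j-\cR_j\bar q)D_q^{-1/2}$ have norms $\lesssim\varpi_j$.
\end{lemma}
\Proof For $\delta_j<1$ use (\ref{fine}). Otherwise pass to the adjoints. Apply (\ref{dens}) to $\hat\Psi$ multiplied by $1$, by $q_1+q_2$, or by $q_1+q_2-\bar q$. Then use the Cauchy--Schwarz inequality in $k$ and $\|m\hat\Psi\|\lesssim1$. \eop

\subsection{Removal of the exceptional modes}
Lemma \ref{crude} allows a pair to collide once in every period of length $1/\eta$. We now show that most pairs collide much less often. Let $s$ run over the numbers $2^is_0$, $i\ge0$, from $s_0=\eta^{2/3}$ up to the first one above $1+4\|u\|$. Define
$$
\vartheta_s=\max\Big(\frac1s,\frac\eta{s^3}\Big),\qquad D^{(s)}=\int_{|u|\le s}\frac{dk}{m(\om-\Om)},\qquad D_1=1+{\sum}_s\vartheta_sD^{(s)} .
$$
\begin{pro}\label{rob}
There is an orthogonal projection $P=\bigoplus P_I$ in $\cE$ with $\rank(1-P)\lesssim\cK(W)$, such that $P^{\otimes2}\cR_jD_1^{-1/2}$ and $P^{\otimes2}\cR_j^qD_1^{-1/2}$ have norms $\lesssim\varpi_j$.
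\end{pro}
\Proof We treat $\cR_j$. The proof for $\cR_j^q$ is the same, since $w_q$ also has smooth form factors. For $\delta_j<1$ use (\ref{fine}). For $1\le\delta_j<1/\eta$ use (\ref{dens}), the bound $\br\Psi\br\lesssim1$, and the term of $D_1$ with the largest $s$. So let $\delta_j\ge1/\eta$.
\smallskip

{\it Step i)} Choose a smooth partition of unity
$$
1=\chi_0(u/s_0)+\sum_{s>s_0}\sum_e\chi_e(u/s),
$$
where $e$ runs over the $2d$ signed coordinate vectors. The functions $\chi_0,\chi_e$ are supported in $|u|\le1/2$, and $e\cdot u\ge2c$ on the support of $\chi_e$. Fix $s>s_0$ and $e$, and write
$$
\chi=\chi_e(u/s)=\int\hat\chi_e(\xi)\,e^{i\xi v/s}\otimes e^{-i\xi v/s}\,d\xi .
$$
We correct $\chi$ so that it almost commutes with the motion. Let $y_\xi(t)$ be the periodic solution of
$$
(i\partial_t+i\eta)y_\xi-[\ve,y_\xi]=[e^{i\xi v},A].
$$
Identify operators on $\hh$ with tensors by the bilinear form. Then $[\ve,\cdot]$ becomes $\Om$, and $[e^{i\xi v},\cdot]$ becomes $e^{i\xi v_1}-e^{i\xi v_2}$. Since $|\om-\Om+i\eta|\ge m/2$, Parseval's identity gives
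\begin{equation}\label{y}
\int_0^T\|y_\xi(t)\|_2^2\,dt\le C|\xi|^2\cK(W).
\end{equation}
The operator
$$
Y=\int\hat\chi_e(\xi)\big(y_{\xi/s}\otimes e^{-i\xi v/s}+e^{i\xi v/s}\otimes y_{-\xi/s}\big)\,d\xi
$$
satisfies $(i\partial_t+i\eta)Y-[\Om,Y]=[\chi,{\bf A}]$.

For $|I|\ge1/\eta$ define the nonnegative operator
$$
S_I=\sum_{s,e,\pm}s^2\int d\xi\,|\hat\chi_e(\pm\xi)|\int_IU^*\big(y_{\xi/s}^*y_{\xi/s}+\eta^{-2}Ay_{\xi/s}^*y_{\xi/s}A\big)U\,dt .
$$
By (\ref{y}), $\sum_I\tr S_I\lesssim\cK(W)$. Let $\hh_I$ be the spectral subspace $\{S_I\le1\}$. Its codimension is at most $\tr S_I$. Let $P_{I'}$ project onto the intersection of all $\hh_I$ with $I\subseteq I'$, and set $P_{I'}=1$ for $|I'|<1/\eta$. Then $\rank(1-P)\lesssim\cK(W)$.

For the adjoint of $P^{\otimes2}\cR_j$ we have $\Psi_I\in\hh_I\otimes\hh_I$ in (\ref{Psi}). The projection onto the momentum supports of the form factors commutes with $\ve,v,A$, and hence with $S_I$. Since $w^*$ sees only its range, we may assume that both momenta of $\Psi_I$ lie in these supports.

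In Steps ii)--iv) we work on one interval $I$, with norms in $L^2(I)$, and normalize $\|\Psi_I\|=1$.
\smallskip

{\it Step ii)} Put $\Upsilon=Y\Psi$ and $\Xi=\chi\Psi-\Upsilon$. By the definition of $S_I$, we have $\|\Upsilon\|\lesssim1/s$ and $\|Y{\bf A}\Psi\|\lesssim\eta/s$. The equation for $Y$ gives
$$
\cL\Upsilon=[\chi,{\bf A}]\Psi-i\eta\Upsilon+Y{\bf A}\Psi,\qquad
(\cL-{\bf A})\Xi=({\bf A}+i\eta)\Upsilon-Y{\bf A}\Psi .
$$
Recall that $s\ge\eta$ and $1/\eta\le|I|\le\eta^{-2}$. Using (\ref{sob}) for $\Upsilon$, we obtain
\begin{equation}\label{XiU}
\|\cL\Upsilon\|\lesssim1,\qquad\|(\cL-{\bf A})\Xi\|\lesssim\frac\eta s,\qquad\|\Xi\|\lesssim\frac1\eta,\qquad\sup_{t\in I}\|\Xi(t)\|^2\lesssim\frac1s .
\end{equation}

{\it Step iii)} We turn to the Morawetz estimate. Let $r=e\cdot(x_1-x_2)$ and $\Delta=C_1\max(s/\eta,1/s)$, with a large constant $C_1$. Set
$$
h(r)=\sum_{l\in\Z}h_0\Big(\frac{r+lL}\Delta\Big),\qquad h_0(r)=\frac{\sin^2r}{r^2}+\frac{\cos^2r}{(r-\pi/2)^2}.
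$$
The function $h_0$ is comparable to $(1+r^2)^{-1}$, and its derivatives are $O(h_0)$. Hence
$$
\frac c{1+r^2}\le h\le C,\qquad|h'|\le\frac{Ch}\Delta,\qquad|h''|\le\frac{Ch}{\Delta^2},\qquad h(r+z)\le C(1+z^2)h(r).
$$
Multiplication by $h$ preserves the total momentum and shifts each momentum by at most $2/\Delta$. So for large $C_1$ the function
$$
\Phi:=h\chi\Psi=h\Xi+h\Upsilon
$$
is supported on admissible pairs with $e\cdot u\ge cs$ and $|u|\le s$.

Let $G(r)$ be an $L$-periodic function with $G'=h^2/\Delta-{\rm const}$ and $G(0)=0$. The constant is $O(1/L)$, and $|G|\le C$. The kernels of $\ve$ and $A/\eta$ decay rapidly, so Taylor's formula gives, in operator norm,
$$
i[\Om+{\bf A},G]=\Delta^{-1}h\big(e\cdot u+O(\Delta^{-1}+\eta)\big)h+O(1/L).
$$
For large $C_1$ and $T$ the error $O(\Delta^{-1}+\eta)$ is a small multiple of $s$. Substituting $h\Xi=\Phi-h\Upsilon$, we find
$$
\int_I\langle\Xi,i[\Om+{\bf A},G]\Xi\rangle\,dt\ge\Delta^{-1}\big(c's\|\Phi\|^2-C\|\Upsilon\|^2\big)-CL^{-1}\|\Xi\|^2 .
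$$
On the other hand, integrate $\frac d{dt}\langle\Xi,G\Xi\rangle$ over $I$ and use (\ref{XiU}). This shows that the left side is $\lesssim1/s$. Since $\Delta\ge1/s$ and $L\ge T$, we conclude that
\begin{equation}\label{mor}
\|\Phi\|^2+\|h\Xi\|^2\lesssim\Delta/s^2=C_1\vartheta_s/\eta .
\end{equation}

{\it Step iv)} Let $\Pi$ be the projection onto $\{|u|\le s\}$, so that $\Phi=\Pi h\Xi+\Pi h\Upsilon$. We have $i[\Om,h]=(e\cdot u)h'+O(\Delta^{-2})h$, and hence $\Pi[\Om,h]=O(\eta)h$. Also $h{\bf A}=O(\eta)h$. Therefore (\ref{XiU}) and (\ref{mor}) give
$$
\|\Pi h\Xi\|^2\lesssim\frac{\vartheta_s}\eta,\quad\|\cL\Pi h\Xi\|^2\lesssim\eta\vartheta_s,\qquad\|\Pi h\Upsilon\|\lesssim\frac1s,\quad\|\cL\Pi h\Upsilon\|\lesssim1 .
$$

{\it Step v)} We restore the factors $\|\Psi_I\|$ and sum the squares over $I$. Applying (\ref{X}) to the two parts of $\Phi$, we get $\br\Phi\br^2\lesssim\vartheta_s+\eta/s^2+1/s\lesssim\vartheta_s$ on $[0,T]$. Now $w^*\chi\Psi=w^*h^{-1}\Phi$. The bound (\ref{dens}) holds also for $w^*h^{-1}\Phi$, because the form factors decay rapidly in $r$. By the Cauchy--Schwarz inequality in $k$,
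\begin{equation}\label{piece}
\sum_{\rm modes}\frac{|\widehat{w^*\chi\Psi}|^2}{\vartheta_sD^{(s)}}\lesssim1,
\end{equation}
with $0/0=0$. The same is true for $\chi=\chi_0(u/s_0)$ and $s=s_0$, since $\br\Psi\br^2\lesssim1/\eta=\vartheta_{s_0}$. Summing the $O(|\log\eta|)$ pieces, we get $\|D_1^{-1/2}w^*\Psi\|\lesssim1$. \eop

\section{Size of the critical set}
Put $B=\min(D_0,D_1)$. We define the {\it critical set} $\cC$ as the set of modes with $B>1/\eta$ and $\nu\ne0$.
\begin{lemma}\label{size}
i) The modes can be divided into two reflection invariant classes with the following properties. On the first class $\sum B^2\lesssim NT$. On the second class $B\le B_*(p,\alpha)$, where $\sum_{p,\alpha}B_*\lesssim N$.\\
ii) $\sum_\cC B\lesssim N/\eta$. In particular, $|\cC|\lesssim N$.
\end{lemma}
\Proof For $|\om|>\om_0:=1+\|\Om\|$ we have $B\le2$. Write $D_1=1+D'+D''$, where $D'$ contains the terms with $s\ge\eta^{1/2}$. Thus $\vartheta_s=1/s$ in $D'$ and $\vartheta_s=\eta/s^3$ in $D''$. For real $a,b$,
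$$
\sum_{|\om|\le\om_0}\frac1{m(\om-a)}\lesssim T,\qquad\sum_{|\om|\le\om_0}\frac1{m(\om-a)m(\om-b)}\lesssim\frac T{m(a-b)} .
$$
Let the following sums run over the modes with $|\om|\le\om_0$. By {\bf E1}, $\sum D^{(s)}\lesssim NTs^3$. By {\bf E2} with dyadic $y$, $\sum(D^{(s)})^2\lesssim NTs^2$. Also $\sum_{p,\alpha}\sup_\om D^{(s)}\lesssim Ns^3/\eta$, by {\bf E1} and $m\ge\eta$. Hence
$$
\sum D'^2\lesssim NT,\qquad\sum D''\lesssim N/\eta,\qquad\sum_{p,\alpha}\sup_\om D''\lesssim N .
$$
Let the first class consist of the modes with $|\om|\le\om_0$ and $D'\ge1+D''$, and put $B_*=2+2\sup_\om D''$. This proves i). On $\cC$ we have $B\le\eta B^2\le4\eta D'^2$ in the first class, and $B\le4D''$ in the second. This proves ii). \eop

Let $Z=\bigoplus Z_I$ be any contraction of $\cE$ with $\|Z-P\|\le1/T$. Put $\tilde\cR=Z^{\otimes2}\cR$ and $\tilde\cR^q=Z^{\otimes2}\cR^q$. Since $Z$ is block diagonal, the tensors in their ranges still live on nested pairs of intervals. But $\beta$ pairs only disjoint intervals. Thus, for every field $\phi$ and every $j$,
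\begin{equation}\label{tad}
\beta\,\tilde\cR_j\phi=\beta\,\tilde\cR_j^q\phi=0 .
\end{equation}
\begin{cor}\label{HS}
We have $\|\tilde\cR B^{-1/2}\|\lesssim1$. For every multiplier $\mu$ with $|\mu|\le1$,
$$
\|\tilde\cR\mu\tilde\cR^t\|_2^2+\|\tilde\cR^q\mu\tilde\cR^t\|_2^2\lesssim NT .
$$
\end{cor}
\Proof By Lemma \ref{crude}, $\|\cR_j\|+\|\cR^q_j\|\lesssim\varpi_j\sqrt T$. So the bounds of Proposition \ref{rob} remain true with $Z$ in place of $P$. Using them where $D_1\le D_0$, and Lemma \ref{crude} elsewhere, we get
$$
\|\tilde\cR_jB^{-1/2}\|+\|\tilde\cR_j^qB^{-1/2}\|\lesssim\varpi_j .
$$
This proves the first assertion. It also bounds the contribution of the first class of modes to the squared Hilbert--Schmidt norms by $\sum B^2\lesssim NT$.

Now let $\mu$ be supported in the second class. The multiplier $B_*$ does not depend on $\om$, and $U(t)$ is unitary. Computing the Hilbert--Schmidt norm in the variables $(p,t,\alpha)$, we find $\|\tilde\cR_jB_*^{1/2}\|_2^2\le C(j+1)T\sum_{p,\alpha}B_*$. For $j\le j'$ it follows that
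$$
\|\tilde\cR_j\mu\tilde\cR_{j'}^t\|_2\le\|\tilde\cR_jB_*^{1/2}\|_2\,\|\tilde\cR_{j'}B^{-1/2}\|\lesssim\sqrt{(j+1)NT}\,\varpi_{j'} .
$$
The case $j>j'$ is symmetric, and either factor may carry the superscript $q$. It remains to sum over $j$ and $j'$. \eop

\section{Integration over the critical modes}
In this section we prove Proposition \ref{pc}. Let $\Theta$ be a large power of $\log T$, to be fixed in Step iv). We assume that
\begin{equation}\label{small}
|\lam|,|\zeta|\le\eta/\Theta^2 .
\end{equation}
The factors hidden in $\lesssim$ will not depend on $\Theta$. If $|\lam|\le T^{-2}$, we replace $\cC$ by the empty set. Steps i) and ii) are then void, and $\phi=f=0$ below.
\smallskip

{\it Step i)} Let ${\cal W}$ be the space of real fields with modes in $\cC$, and let $P_\cC$ be the projection onto these modes. On $\cC$ define the even multipliers
$$
K=\frac{\Theta T}{D_0},\qquad\sigma=\Big(K+\frac i{\lam\nu}\Big)^{-1},
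$$
and put $\sigma=0$ outside $\cC$. On $\cC$ we have
\begin{equation}\label{sig}
1\le K\le\Theta/\eta,\qquad|\sigma|\le|\lam\nu|,\qquad|i\lam\nu+\sigma|\le\lam^2\nu^2K .
\end{equation}
Choose an orthonormal basis $e_a$ of ${\cal W}$ which diagonalizes $\nu$, $K$ and $B$. Let ${\cal U}(\phi)$ be the evolution over $[0,T]$ generated by $H+\zeta J+X(\phi(t))$. With independent standard Gaussian variables $\xi_a$, set
$$
{\cal Z}(\phi)={\bf E}\,{\cal U}\Big(\phi+i{\sum}_a\sqrt{\sigma_a}\,\xi_ae_a\Big).
$$
Both ${\cal U}$ and ${\cal Z}$ are entire functions of exponential type on ${\cal W}\otimes\C$. We have
\begin{equation}\label{HSt}
e^{-iT(H+\zeta J)}={\cal U}(0)=\int_{\cal W}{\cal Z}(\phi)\,e^{-\frac12(\phi,\sigma^{-1}\phi)}\prod_a\frac{d\phi_a}{\sqrt{2\pi\sigma_a}} .
\end{equation}
Indeed, ${\rm Re}\,\sigma^{-1}=K>0$, so the Taylor series may be integrated termwise. The two Gaussian averages then act as $\exp(\mp\frac12\sum\sigma_a\partial_a^2)$ and cancel.
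\smallskip

{\it Step ii)} Section 5 requires a field of size $O(\eta)$. We suppress larger values by a shift of the contour. Let $\rho:\R\to[0,1]$ be smooth, with $\rho=0$ on $(-\infty,1]$ and $\rho=1$ on $[2,\infty)$. For $\phi\in{\cal W}$ put
$$
f(x,t)=\rho\big(|\phi(x,t)|/\eta\big)\,\phi(x,t),\qquad\phi_1=-\frac{\Theta\lam}\eta\,\nu P_\cC f,\qquad{\cal F}=\eta^{-1}\|f\|^2+\|f\|_{L^1}.
$$
Then $|\phi-f|\le2\eta$ and $(\phi,f)\ge\eta{\cal F}/2$. At the point $\phi+i\phi_1$, the real part of the exponent in (\ref{HSt}) is
\begin{equation}\label{weight}
-\frac12(\phi,K\phi)+\frac12(\phi_1,K\phi_1)-\frac\Theta\eta(\phi,f)\le-\frac12(\phi,K\phi)-\frac\Theta4{\cal F},
\end{equation}
by (\ref{small}) and (\ref{sig}). Along $\phi+i\tau\phi_1$, $0\le\tau\le1$, the same calculation gives the upper bound $-\frac12(\phi,K\phi)$. So by Stokes' theorem we may move the contour in (\ref{HSt}) to $\phi+i\phi_1$. The map $\phi\mapsto\phi_1$ has Lipschitz constant at most one. Hence the Jacobian has modulus at most $2^{|\cC|}$.
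\smallskip

{\it Step iii)} We claim that
\begin{equation}\label{Zb}
\log\|{\cal Z}(\phi+i\phi_1)\|\lesssim N+\Theta^{-1}(\phi,K\phi)+{\cal F}.
\end{equation}
Apply Section 5 to $W=\phi-f+\lam\phi^0$. We have $\cK(\phi^0)=0$, because $u=0$ at $p=0$ in charge zero. So (\ref{DD}) gives
\begin{equation}\label{KW}
\cK(W)\lesssim\Theta^{-1}(\phi,K\phi)+{\cal F}.
\end{equation}
Pass to the interaction picture with respect to the unitary evolution generated by $H_0+X(W(t))$. In this picture $\gamma(g)$ becomes $\gamma(U(t)^*g)$. Use (\ref{V}), (\ref{J}) and Lemma \ref{time}, and average over $\xi$ by dominated convergence. Up to a unitary factor, ${\cal Z}(\phi+i\phi_1)=\lim_{\ell\to\infty}{\cal T}(e^{\bf F})$, where
\begin{align*}
{\bf F}={}&\cR(f+i\phi_1)-\frac{i\lam}6\cR\nu\cR^t-\frac\zeta6\big(\cR^q\nu\cR^t+\cR\nu(\cR^q)^t\big)\\
&-\frac12{\sum}_a\sigma_a\,\cR e_a\wedge\cR e_a .
\end{align*}
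Apply Lemma \ref{cut} with $r_i=1/T$ to the union of orthonormal bases of the spaces $\ker P_I$. By Proposition \ref{rob} the logarithm of the resulting factor is $\lesssim\cK(W)$. The operators $\cR,\cR^q$ are thereby replaced by $\tilde\cR,\tilde\cR^q$.

The tensor of $b\wedge b$ is $\frac13(b_{ij}b_{kl}-b_{ik}b_{jl}+b_{il}b_{jk})$. So the quartic part $F_4$ of $Z_*{\bf F}$ has the form (\ref{F4}), with $b^a=\sqrt{\sigma_a/6}\,\tilde\cR e_a$ and
$$
R=-\frac16\tilde\cR(i\lam\nu+\sigma)\tilde\cR^t-\frac\zeta6\big(\tilde\cR^q\nu\tilde\cR^t+\tilde\cR\nu(\tilde\cR^q)^t\big).
$$
We check the assumptions of Proposition \ref{exp}. Clearly $R=R^t$, and $R\beta=0$ by (\ref{tad}). On $\cC$ we have $B|i\lam\nu+\sigma|\le C\Theta\lam^2T$ by (\ref{sig}). Outside $\cC$ we have $B|\lam\nu|\le C|\lam|/\eta$, or $B|\lam\nu|\le C/T$ in the case $|\lam|\le T^{-2}$. In the second term of $R$ we may replace $\tilde\cR^q$ by $\tilde\cR^q-\tilde\cR\bar q$, because $\bar q^t=-\bar q$. Thus Corollary \ref{HS}, Lemma \ref{crude} and (\ref{DD}) give
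$$
\|R\|\lesssim\Theta\lam^2T+|\lam|/\eta+T^{-1}+|\zeta|\sup(D_0D_q)^{1/2}\lesssim\Theta^{-2}+T^{-1}.
$$
Hence $\|R\|\le\kappa$ if $\Theta$ is a large enough power of $\log T$. Next, Corollary \ref{HS} and Lemma \ref{size} give
$$
\|F_4\|_2^2\lesssim\eta^2NT=N,\qquad{\sum}_a\|b^a\|_2^2\lesssim\eta{\sum}_\cC B\lesssim N .
$$
Here we used that the two terms of the sum in (\ref{F4}) arise from $\frac16\tilde\cR\sigma\tilde\cR^t$ by permutations of the indices.

For the quadratic part write $f+i\phi_1=\phi'+\phi''$, where
$$
\phi'=\Big(1-i\frac{\Theta\lam}\eta\nu\Big)f,\qquad\phi''=i\frac{\Theta\lam}\eta\nu(1-P_\cC)f .
$$
The field $\phi''$ contains only modes with $B\le1/\eta$. Put
$$
F_2'=\sum_{\delta_j\ge1}\tilde\cR_j\phi',\qquad F_2=\sum_{\delta_j<1}\tilde\cR_j\phi'+\tilde\cR\phi'' .
$$
The triangle inequality in $(x,t)$ gives $\|F_2'\|_1\lesssim\|f\|_{L^1}$. By (\ref{fine}) and Corollary \ref{HS}, $\|F_2\|_2^2\lesssim\|f\|^2/\eta$. Also $\beta F_2=0$ by (\ref{tad}). So Proposition \ref{exp} gives $\log|e^{Z_*{\bf F}}|_\beta\lesssim N+{\cal F}$, uniformly in $\ell$. Together with (\ref{TG}) and (\ref{KW}), this proves (\ref{Zb}).
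\smallskip

{\it Step iv)} Fix $\Theta$ so that it also exceeds four times the factor hidden in (\ref{Zb}). Then (\ref{HSt}), (\ref{weight}) and (\ref{Zb}) give
$$
\|{\cal U}(0)\|\le e^{\Theta N}2^{|\cC|}\int_{\cal W}e^{-\frac14(\phi,K\phi)}\prod_a\frac{d\phi_a}{\sqrt{2\pi|\sigma_a|}}
=e^{\Theta N}\prod_a\Big(\frac8{K_a|\sigma_a|}\Big)^{1/2}.
$$
If the product is not empty, then $|\lam|>T^{-2}$, and so $(K_a|\sigma_a|)^{-1}\le1+|\lam\nu_a|^{-1}\le CT^2$. Since $|\cC|\lesssim N$, we obtain (\ref{cplx}). This proves Proposition \ref{pc}, and hence Theorem A. \eop

\section{Appendix: Verification of the conditions}
\subsection{Proof of Lemmas \ref{ex1} and \ref{ex2}}
{\it Step 1}\ Suppose that {\bf E1} holds and that, for $y\ge\eta$,
\begin{equation}\label{reg}
\mes\{k:|\ve^+-\om|\le y\}\lesssim y,\qquad\mes\{k:|\ve^--\om|\le y\}\lesssim y/|p| .
\end{equation}
We show that all the other conditions follow. For the sign $+$ we have $D[1]\lesssim1/\eta$. For the sign $-$ we have $D[1]\lesssim1/(\eta|p|)$ and $|u|+|q^-|\le C|p|$. This gives {\bf E3}, and {\bf EQ} for every smooth $q$. For both signs the measure in {\bf E2} is
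$$
\lesssim y\int|p|^{-1}\mes\{k:|u|\le s\}\,dp\lesssim ys^2 .
$$
Here we used {\bf E1} on $|p|\ge s$, and $d\ge3$ on $|p|\le s$.

{\it Step 2}\ In Lemma \ref{ex1} the admissible pairs have $|p|\le3<\pi$. For them $\ve^+=2|k-p/2|^2+|p|^2/2$ and $\ve^-=2k\cdot p-|p|^2$. So {\bf E1} and (\ref{reg}) hold, and Lemma \ref{ex1} is proved.

{\it Step 3}\ For Lemma \ref{ex2}, consider the functions $\ve^+(p,\cdot)$, the functions $\ve^-(p,\cdot)/|p|$ with $p\ne0$, and their limits $e\cdot\nabla\ve$ with $|e|=1$. They form a compact family in $C^\infty(\T^d)$. We require two properties:
\smallskip\\
a) the Hessian $\ve''$ has rank at least three everywhere;\\
b) every function of the family has a Hessian of rank at least two at each of its critical points.
\smallskip\\
Both are open conditions on $\ve$. By a), three components of $\nabla\ve$ can be used locally as coordinates, which gives {\bf E1}. By b), near each point a function of the family has either a nonzero gradient or a nondegenerate Hessian along a two-dimensional plane. The Morse lemma in that plane and compactness bound the measure of its level strips of width $y$ by $Cy\log(2+1/y)$. This gives (\ref{reg}).

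It remains to prove density. With degree $r\ge4$ one can prescribe the 3-jet of $\ve$ at any point $k^0$, using polynomials in $\sin(k_j-k_j^0)$. One can also prescribe the 2-jets at any two distinct points $k^0,k^1$, using in addition the factor $(\sum_j(1-\cos(k_j-k_j^1)))^2$. A failure of a) at a given point therefore has codimension $(d-1)(d-2)/2>d$. A failure of b) at two given distinct momenta, or at a given $(k,e)$, has codimension $d+d(d-1)/2>2d$. Coinciding momenta in $\ve^+$ are covered by a). The points range over manifolds of dimension at most $d$, resp. $2d$. So the exceptional $\ve$ form a null set. \eop

\subsection{Proof of Lemma \ref{ex3}}
{\it Step 1}\ After the shift $k_j\mapsto k_j+\pi/2$, both $-2\cos k_j$ and $f_j$ become combinations of the functions $\sin lk_j$. For either sign, such a function contributes $\sin lk_j+\sin l(p_j'-k_j)$ to the pair, where $p_j'$ is $p_j$ or $p_j-\pi$. This sum equals $2\sin(lp_j'/2)\cos l(k_j-p_j'/2)$. Hence, in suitably shifted variables $\theta_j$,
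$$
\Om=\sum_jb_j\cos\theta_j,\qquad u_j=-b_j\sin\theta_j,\qquad q^\pm=\sum_jb_jP_j(\cos\theta_j).
$$
Here $b_j=4|\sin(p'_j/2)|$, and the $P_j$ are polynomials with bounded degrees and coefficients.

{\it Step 2}\ For each $j$ we have $\mes\{(p_j,\theta_j):|u_j|\le s\}\lesssim\min(s,1)$. This gives {\bf E1}. For {\bf E2}, enlarge the condition $|u|\le s$ to $\max_j|u_j|\le s$, and majorize the energy constraint by a Fej\'er kernel. The measure is then at most
$$
Cy\int_{|t|\le1/y}\Big(\int dp_1\Big|\int_{|u_1|\le s}e^{itb_1\cos\theta_1}d\theta_1\Big|^2\Big)^ddt .
$$
By van der Corput's lemma the innermost integral is $O((1+|t|b_1)^{-1/2})$. So the integral over $p_1$ is $\lesssim\min(1,s,1/|t|)$. Since $d\ge3$, {\bf E2} follows.

{\it Step 3}\ For {\bf E3} and {\bf EQ} we may assume that $|\om|\le C$, that $b_1\ge b_2\ge\dots$ and that $b_1>0$. Put $a=\big||\om|-b_1\big|+b_2+\eta$. We claim that, for $y\ge\eta$,
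\begin{equation}\label{strip}
\mes\{\theta:|\Om-\om|\le y\}\lesssim y(b_1a)^{-1/2}.
\end{equation}
Let $c$ be small. If $y\ge ca$, integration in $\theta_1$ gives the bound $C(y/b_1)^{1/2}$, which suffices. If $b_2\ge ca$, the Fej\'er kernel gives the bound
$$
Cy\int_{|t|\le1/y}\frac{dt}{\sqrt{(1+|t|b_1)(1+|t|b_2)}}\lesssim y(b_1b_2)^{-1/2}.
$$
In the remaining case $b_1-|b_1\cos\theta_1|\ge a/4$ on the set in (\ref{strip}). There $u_1^2\ge b_1a/4$, and (\ref{strip}) follows again.

By (\ref{strip}), $D[1]\lesssim\eta^{-1}(b_1a)^{-1/2}$ and $\int m^{-1}d\theta\lesssim(b_1a)^{-1/2}$. Furthermore,
$$
|u|^2\le Cb_1\big(b_1-|b_1\cos\theta_1|\big)+Cb_2^2\le Cb_1(a+m).
$$
Hence $D[1]D[u]\lesssim\eta^{-2}+(\eta a)^{-1}\lesssim\eta^{-2}$, which is {\bf E3}.

Finally, let $z_0$ be the point of $[-1,1]$ nearest to $\om/b_1$, and put $z=b_1P_1(z_0)$. Then $|q^\pm-z|\le C(b_2+m)$. Therefore $D[1]D[q^\pm-z]\le C(b_2^2D[1]^2+D[1])\lesssim\eta^{-2}$, which is {\bf EQ}. \eop

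\end{document}
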